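\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\bP{{\bf P}}
\newcommand\bE{{\bf E}}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\sM{\mathsf M}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[]{Zero temperature stochastic Ising model in a box: the lifetime is the shortest side times the longest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero temperature Glauber dynamics of the Ising model in a box with arbitrary sides $2\le L_1\le\dots\le L_d$ and ``$+$'' boundary conditions. In dimension $d=3$ we show that the time $\tau_+$ needed to erase all the ``$-$'' spins is of order $L_1L_3$, uniformly in the three sides and without logarithmic corrections. The case of equal sides is Lifshitz's law. For long boxes the answer differs from the value $L_1L_2$ suggested by isotropic motion by mean curvature. In dimension $d\ge4$ we show that $\tau_+$ is of order $L_1L_d$ whenever $L_d\ge L_{d-2}\log L_1$, and we determine it within a factor $\log L_1$ for all other boxes. The upper bound rests on a change of measure from a driven dynamics of lozenge tilings. The lower bound rests on a weighted $\ell^2$ estimate for a droplet which is trimmed on many scales.
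\end{abstract}

\maketitle

\section{Introduction}

A basic question about the stochastic Ising model is how long a droplet of one phase survives inside the other. Its boundary is expected to move with a speed proportional to its curvature. This leads to Lifshitz's law \cite{Lif}: a droplet of linear size $L$ has a lifetime $\tau_+$ of order $L^2$.

At zero temperature the planar case is well understood, up to the scaling limit of the droplet \cite{CSS,FSS,CMST,LST}. In dimension three, Caputo, Martinelli, Simenhaus and Toninelli \cite[Theorem 1]{CMST} proved that a cube of side $2L+1$ satisfies
\begin{equation}\label{eq:old}
\bP\Big(\frac{L^2}{c\log L}\le\tau_+\le cL^2(\log L)^c\Big)\ge1-\frac cL .
\end{equation}
Lacoin \cite{Lac} extended the upper bound to $d\ge4$, where he noted that the available lower bound was only linear in $L$. For the closely related dynamics of lozenge tilings, mixing times $L^{2+o(1)}$ were obtained in \cite{CMT,LT,AT}. At fixed positive temperature, a polynomial bound in $d=2$ was proved only recently \cite{GG}.

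These results concern domains with a single length scale. Here we treat all boxes, with sides $L_1\le\dots\le L_d$ of unrelated sizes, and we look for the exact order of $\tau_+$. For a three-dimensional box, \eqref{eq:old} and monotonicity only place $\tau_+$ roughly between $L_1^2$ and $L_3^2$. Isotropic motion by mean curvature suggests $L_1L_2$, since it makes a long bar collapse onto its axis. The Ising droplet behaves differently. The long edges of a bar are stable, so the bar is eroded from its ends, by a front of curvature $1/L_1$ which has to travel a distance $L_3$.

Our first contribution is an upper bound of order $L_1L_3$, with an extension to $d\ge4$. As in \cite{CMST} we peel off layers of logarithmic thickness, and for $d\ge4$ we use the slicing of \cite{Lac}. The local step is different, for two reasons: no logarithm may be lost, and the front of a slab is curved in one direction only. It combines:
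\begin{enumerate}[(i)]
\item the growth process of Borodin and Ferrari \cite{BF}, which preserves the uniform measure on periodic tilings \cite{Ton}, and whose jumps are one-sided versions of the tower moves of \cite{LRS,Wil};
\item a Gaussian bound for this measure, which we prove by adapting the Lieb--Thirring inequality at positive density of Frank, Lewin, Lieb and Seiringer \cite{FLLS}.
\end{enumerate}
The drive in (i) pushes a flat interface at a constant speed. We switch it off in a long strip and show, using (ii), that this change of measure is too cheap to leave the strip behind.

Our second contribution is a lower bound of order $L_1L_d$ in every dimension $d\ge3$. It uses Davies' exponential weights \cite{Dav}. That method is designed for reversible chains, whereas a row of ``$-$'' spins disappears irreversibly, and paying for the rows one at a time costs a logarithm. We avoid this loss by removing short rows in batches, on a whole hierarchy of scales.

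\section{Model and preliminaries}

Let $d\ge3$ and $\Lambda=\prod_{i=1}^d\{1,\dots,L_i\}$ with $2\le L_1\le\dots\le L_d$. Spins outside $\Lambda$ are ``$+$''. Each site carries two independent Poisson clocks of rate $1/2$, labelled $+$ and $-$. When a clock rings, the spin takes the sign of the strict majority of its $2d$ neighbors if there is one, and the label of the clock otherwise. Let $A_t$ be the set of ``$-$'' spins at time $t$, with $A_0=\Lambda$ unless otherwise stated, and let
\[
\tau_+=\inf\{t>0:A_t=\emptyset\}.
\]

\subsection{Monotonicity and speed of propagation}
If the same clocks are used, $A_t$ is an increasing function of the initial set, of the domain, and of any set of spins that we choose to freeze to ``$-$''.

Fix a time $T$. A \emph{chain} of length $r$ ending at $v$ is a sequence of $r$ rings at increasing times in $[0,T]$, at sites each adjacent to the next, the last site being $v$. A union bound gives
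\begin{equation}\label{eq:chain}
\bP(\text{some chain of length $r$ ends at $v$})\le\frac{(2dT)^r}{r!}\le e^{-r}\qquad\text{if }r\ge15dT .
\end{equation}
If there is no such chain, the history of the spin at $v$ depends only on the data within $\ell^1$ distance $r$ of $v$.

\medskip
\noindent{\bf Notational conventions.} The letters $c,C$ denote positive constants which depend at most on $d$ and may change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$.

\section{Results}

Put $\bar L=L_2+\dots+L_{d-2}$, so that $\bar L=0$ when $d=3$.

\begin{theo}\label{th:main}
For every $d\ge3$ there exist $c,C>0$ such that, for all $2\le L_1\le\dots\le L_d$,
\begin{align}
\bP(\tau_+\le cL_1L_d)&\le e^{-c|\Lambda|/L_1},\label{eq:lower}\\
\bP(\tau_+>t)&\le e^{-ct/L_1}\qquad\text{for all }t\ge CL_1(L_d+\bar L\log L_1).\label{eq:upper}
\end{align}
In particular, $\bE\tau_+\asymp L_1L_3$ for every box in dimension three. For $d\ge4$, $\bE\tau_+\asymp L_1L_d$ for every box with $L_d\ge L_{d-2}\log L_1$.
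\end{theo}

\begin{rem}\
\begin{enumerate}
\item For the three-dimensional cube, both logarithms in \eqref{eq:old} disappear and the error probability becomes $e^{-cL}$.
\item The lower bound \eqref{eq:lower} needs no condition on the shape, and its exponent has the order of the surface area of $\Lambda$.
\item At inverse temperature $\beta\ge C\log L_d$, the heat-bath dynamics agrees with the one above until time $L_d^3$ with probability $1-1/L_d$, and the Gibbs measure gives mass at least $1-1/L_d$ to the ``$+$'' configuration. As in \cite[Lemma 1]{CMST}, for large $L_d$ its mixing time therefore lies between $cL_1L_d$ and $CL_1(L_d+\bar L\log L_1)$.
\end{enumerate}
\end{rem}

One question is left open. We expect $\bE\tau_+\asymp L_1L_d$ for all boxes in all dimensions, but we do not prove it when $d\ge4$ and $L_d\ll L_{d-2}\log L_1$. For cubes in $d\ge4$ we only obtain $cL^2\le\bE\tau_+\le CL^2\log L$. The logarithm is the spacing at which three-dimensional slices no longer interact.

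Section \ref{sec:UB} derives \eqref{eq:upper} from a local statement, Proposition \ref{prop:step}. The equilibrium estimates needed for that statement are in Section \ref{sec:fluct}, and its proof is in Section \ref{sec:drive}. Section \ref{sec:LB} proves \eqref{eq:lower} and can be read independently.

\section{The lifetime of a box (upper bound)}\label{sec:UB}

\subsection{A basic tool: dynamics of monotone surfaces}
Let $\TT=\{(x,u)\in\ZZ^2:x+u\text{ even}\}$. The six neighbors of a point of $\TT$ are at displacements $(\pm1,\pm1)$ and $(\pm2,0)$. A \emph{height function} is a map $h:\TT\to\ZZ$ such that
\begin{equation}\label{eq:height}
h(x+1,u\pm1)\le h(x,u)\le h(x+2,u)+1 .
\end{equation}
The integer part of a real function satisfying \eqref{eq:height} is a height function, and so is the maximum of two height functions. To $h$ we associate the set
\[
\{z\in\ZZ^3:\ z_1\le h(x(z),u(z))\},\qquad x(z)=z_2+z_3-2z_1,\quad u(z)=z_2-z_3 .
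\]
It is closed under decreasing any coordinate. In such a configuration a spin can flip only at a tie. So the Ising dynamics on $\ZZ^3$ preserves this class of sets, and it changes $h(p)$ by $\pm1$ at rate $1/2$ whenever the result is a height function. We call this the \emph{surface dynamics}. Freezing to ``$-$'' the set associated with a height function $f$ imposes the \emph{floor} $h\ge f$.

In Sections \ref{sec:fluct} and \ref{sec:drive} we realize the surface dynamics with an up clock and a down clock of rate $1/2$ at each $p=(x,u)\in\TT$. They replace $h(p)$ respectively by
\begin{gather*}
\min\{h(p)+1,\ h(x-1,u\pm1),\ h(x+2,u)+1\},\\
\max\{h(p)-1,\ h(x+1,u\pm1),\ h(x-2,u)-1,\ f(p)\}.
\end{gather*}
These maps are increasing in $h$ and $f$. Hence the trajectory is increasing in the initial condition, the floor and the up clocks, and decreasing in the down clocks. Bound \eqref{eq:chain} holds for these clocks with $d=3$.

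\begin{prop}\label{prop:step}
There are constants $M\in\mathbb N$, $\delta\in(0,1)$ and $c_*,C_*,\Gamma_0>0$ with the following property. Let $\Gamma\ge\Gamma_0$, let $\ell\ge\ell_0(\Gamma)$ be an integer, and put
\[
D=\Gamma\log\ell,\qquad T=(M\ell)^2 .
\]
Let $\Phi\in C^1(\RR)$ be concave with $0.245\le-2\Phi'\le0.255$. Let $h_t$ be the surface dynamics started from $h_0(x,u)=\lfloor\Phi(x)\rfloor$, with a floor $f\le h_0-D$. Then, for every $p=(x,u)\in\TT$:
\begin{enumerate}[(i)]
\item $\bP(\sup_{t\le T}h_t(p)\ge\Phi(x)+y)\le\ell^{C_*}e^{-y/8}$ for all $y\ge0$;
\item if $\Phi(x+r)\le\Phi(x)+\Phi'(x)r-D$ for all $|r|\ge\ell-1$, then
\[
\bP\big(h_T(p)\ge\Phi(x)-\delta D\big)\le e^{-c_*D}.
\]
\end{enumerate}
\end{prop}

\subsection{Upper bound on the lifetime}
We shall take $\Gamma$ large, and then $L_*$ large in terms of $\Gamma$. Exponents $C$ in expressions $\ell^C$ do not depend on $\Gamma$. Put
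\[
L=\max(L_1,L_*),\qquad \ell=\lceil200\sqrt{\Gamma L\log L}\,\rceil,\qquad K=10D,\qquad \theta=\min(c_*/2,1/144).
\]
Then $\sqrt L\le\ell\le L$ and $T\asymp LD$. Define $\Phi$ by $\Phi(0)=0$ and
\[
\Phi'(x)=-\frac18-\frac{x}{10^4L}\quad\text{for }|x|\le20L,
\]
with $\Phi'$ constant on each of the two remaining half-lines. It satisfies the general assumptions of Proposition \ref{prop:step}. It satisfies the assumption in (ii) for $|x|\le19L$, because $(\ell-1)^2\ge2\cdot10^4LD$. Set
\[
\chi(z)=x(z)-\Phi^{-1}(z_1),\qquad \cV_a=\{z\in\ZZ^3:\chi(z)\le a\},\qquad Z(X)=\sum_{z\in X}e^{\theta\chi(z)} .
\]
The function $\chi$ is $7$-Lipschitz for the $\ell^1$ norm, and $\cV_a$ has height function $\lfloor\Phi(x-a)\rfloor$.

\begin{lemma}\label{lem:contract}
Let $X,X'$ be subsets of a finite box contained in the slab $\{z\in\ZZ^3:1\le z_1\le L\}$. Let $X_t$ be the dynamics in this box with ``$+$'' boundary conditions, started from $X\cup X'$, with the spins of $X'$ frozen to ``$-$''. Then, with $\Sigma=Z(X)+e^{\theta K}Z(X')$,
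\[
\bE Z\Big(\bigcup_{t\le T}X_t\Big)\le\ell^C\,\Sigma,\qquad \bE Z(X_T)\le\ell^Ce^{-\theta\delta D}\,\Sigma .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:contract} (assuming Proposition \ref{prop:step})]
Let $B^a_t$ be the dynamics on $\ZZ^3$ started from $\cV_a$, with $\cV_{a-K}$ frozen. Since $1/9\le-\Phi'\le1/7$, its floor is at least $D$ below its initial height. Take $z$ in the slab and write $r=\chi(z)-a$, so that $z_1=\Phi(x(z)-a-r)$.

If $r\ge0$, then $z_1\ge\Phi(x(z)-a)+r/9$, and (i) gives $\bP(\exists t\le T:z\in B^a_t)\le\ell^Ce^{-r/72}$. If $-\delta D\le r\le D$, then $z_1\ge\Phi(x(z)-a)-\delta D$ and $|x(z)-a|\le10L$, and (ii) gives $\bP(z\in B_T^a)\le e^{-c_*D}$. Considering separately $r<-\delta D$, $-\delta D\le r\le D$ and $r>D$, we get for every $r$
\begin{equation}\label{eq:weighted}
e^{\theta\chi(z)}\bP(\exists t\le T:z\in B^a_t)\le\ell^Ce^{\theta a},\qquad
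e^{\theta\chi(z)}\bP(z\in B^a_T)\le\ell^Ce^{\theta a-\theta\delta D}.
\end{equation}

Put $\varrho=45T$. Let $a(z)\ge-\infty$ be the least $a$ such that, within distance $\varrho$ of $z$, the set $X$ is contained in $\cV_a$ and $X'$ is contained in $\cV_{a-K}$. If no chain of length $\varrho$ ends at $z$, then $z\in X_t$ implies $z\in B_t^{a(z)}$, by monotonicity. A ball of radius $\varrho$ has at most $\ell^C$ points, so $\sum_ze^{\theta a(z)}\le\ell^C\Sigma$. By \eqref{eq:weighted}, this case contributes at most the stated amounts.

Finally, $z$ can become ``$-$'' only through a chain of length at least $\dist(z,X\cup X')$. By \eqref{eq:chain}, the case where a chain of length $\varrho$ ends at $z$ contributes at most
\[
\sum_{z'\in X\cup X'}e^{\theta\chi(z')}\sum_{z\in\ZZ^3}e^{7\theta|z-z'|-\max(\varrho,|z-z'|)}\le Ce^{-\varrho/2}\,\Sigma .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper} (assuming Proposition \ref{prop:step})]
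Write a site $v\in\Lambda$ as $(z,y)$, with $z=(v_1,v_{d-1},v_d)$ and $y=(v_2,\dots,v_{d-2})$. If $d=3$ there is a single slice $y$. Let $|y|$ be the sum of the coordinates of $y$, and define
\[
\cZ(A)=\sum_{(z,y)\in A}e^{\theta(\chi(z)+2K|y|)}.
\]
We claim that, for every initial set $A_0\subset\Lambda$,
\begin{equation}\label{eq:lyap}
\bE\cZ(A_T)\le e^{-\theta\delta D/2}\cZ(A_0).
\end{equation}

Define three-dimensional processes $X^y_t$ in decreasing order of $|y|$, and let $U_y=\bigcup_{t\le T}X_t^y$, with $U_y=\emptyset$ if $y$ is not a slice of $\Lambda$. The process $X^y_t$ is that of Lemma \ref{lem:contract}, run with the clocks of slice $y$. Its set $X$ is the slice $y$ of $A_0$, and $X'=\bigcup_iU_{y+e_i}$, which is independent of these clocks.

The slice $y$ of $A_t$ is contained in $X_t^y$ for $t\le T$, by induction on the rings. Indeed, if $z\notin X'$, then the $d-3$ neighbors $(z,y+e_i)$ are ``$+$''. So whenever the three-dimensional rule gives ``$+$'', so does the $d$-dimensional one.

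Put $\mathcal U=\sum_ye^{2\theta K|y|}\bE Z(U_y)$. Summing Lemma \ref{lem:contract} over $y$ gives
\[
\mathcal U\le\ell^C\big(\cZ(A_0)+de^{-\theta K}\mathcal U\big),\qquad
\bE\cZ(A_T)\le\ell^Ce^{-\theta\delta D}\big(\cZ(A_0)+de^{-\theta K}\mathcal U\big).
\]
For $\Gamma$ large, the first inequality implies $de^{-\theta K}\mathcal U\le\cZ(A_0)$, and the second then implies \eqref{eq:lyap}.

The oscillation of $\chi(z)+2K|y|$ over $\Lambda$ is at most $C(L_d+\bar L\log L_1)$, and $|\Lambda|\le e^{dL_d}$. Iterating \eqref{eq:lyap} and applying Markov's inequality,
\[
\bP(\tau_+>kT)\le\exp\big(C(L_d+\bar L\log L_1)-k\theta\delta D/2\big),\qquad k\in\mathbb N .
\]
Since $T\asymp L_1D$ and $D\le CL_d$, this is \eqref{eq:upper}.
\end{proof}

\section{Estimates on height fluctuations of periodic surfaces}\label{sec:fluct}

\subsection{Paths and blocks}
For $x+u$ odd define the $\{0,1\}$-valued variables
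\[
\xi^+(x,u)=h(x,u+1)-h(x+1,u),\qquad \xi^-(x,u)=h(x-1,u)-h(x,u+1),\qquad \eta=\xi^++\xi^-.
\]
Draw a step from $(x,u)$ to $(x\pm1,u+1)$ when $\xi^\pm(x,u)=1$. This identifies height functions, up to a constant, with families of disjoint paths, and $\eta$ is the indicator of the occupied sites.

A point $(x,u)\in\TT$ carries a \emph{peak} if a path visits $(x,u-1),(x+1,u),(x,u+1)$. It carries a \emph{valley} if a path visits $(x,u-1),(x-1,u),(x,u+1)$. Lowering $h$ at a point turns a peak into a valley. A \emph{block} $B$ is a maximal set of consecutive points $(x,u),(x+2,u),\dots$ of one column, each carrying a peak or a valley. Its size is denoted by $g=g_B$.

Since the paths are disjoint, the peaks of a block are its $k$ points with largest $x$, for some $0\le k\le g$. By maximality, no other path passes next to the two ends of the block. Thus $k$ can be changed to any value in $\{0,\dots,g\}$, and this does not alter the blocks of that column.

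We work on the torus $(\ZZ/2N\ZZ)\times(\ZZ/2N'\ZZ)$. Let $n$ be odd with
\[
\rho=n/N\in[0.24,0.26],
\]
and let $\nu$ be the uniform measure on path families with $n$ occupied sites in each column. The period $N'$ is taken sufficiently large in terms of $N$. A configuration lifts to a height function $h$ on $\TT$, and we put $\bar h(x,u)=h(x,u)+\rho x/2$. The increments of $\bar h$ along the edges $(\pm1,\pm1)$ are, up to sign, the variables $\xi^\pm-\rho/2$.

\subsection{A Gaussian bound}
The one-dimensional inequality of \cite{FLLS} has a logarithmic singularity at twice the Fermi momentum. We remove it with the filter
\[
F\phi(x,u)=\phi(x-2,u)+\phi(x+2,u)-2\cos(2\pi\rho)\,\phi(x,u).
\]
With $\alpha=2-2\cos(2\pi\rho)\in[1.87,2.13]$, we have $F\bar h=\alpha\bar h+O(1)$.

\begin{prop}\label{prop:gauss}
Let $\psi^\pm$ be supported in $\{|u|\le N\}$, with $|\psi^\pm|\le1$. Then
\[
\nu\Big[\exp\sum_{\pm}\sum_{x,u}\psi^\pm\,F(\xi^\pm-\rho/2)\Big]\le2\exp\Big(C\sum_\pm\sum_{x,u}(\psi^\pm)^2\Big).
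\]
\end{prop}

\begin{proof}
Put $v^\pm=F\psi^\pm$. Let $\sM_u$ be the $N\times N$ matrix from column $u$ to column $u+1$ with entries $\sM_u(x\pm1,x)=e^{v^\pm(x,u)}$, and let $\sM$ be the same matrix for $v=0$. One step of the $n$ paths preserves their cyclic order, and cyclic permutations of an odd number of objects are even. Hence the weighted transfer matrix of the paths is $\wedge^n\sM_u$.

The matrix $H_0=\sM^*\sM$ has eigenvectors $N^{-1/2}e^{i\kappa x/2}$ and eigenvalues $2+2\cos\kappa$, with $\kappa\in\frac{2\pi}N\ZZ\cap(-\pi,\pi]$. The $n$ largest correspond to $|\kappa|<\pi\rho$. Let $\lambda^2$ be their product and $P_0$ the projection on their eigenvectors. The top singular value $\lambda$ of $\wedge^n\sM$ is simple. So, for $N'$ large,
\[
\nu\Big[\exp\sum_\pm\sum_{x,u}v^\pm\xi^\pm\Big]\le2\prod_{|u|\le N}\frac{\|\wedge^n\sM_u\|}{\lambda}.
\]
Fix a column $u$ and let $\|\psi\|$ be the $\ell^2$ norm in that column. It suffices to prove
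\begin{equation}\label{eq:column}
2\log\|\wedge^n\sM_u\|\le2\log\lambda+\rho\sum_x(v^++v^-)+C\|\psi\|^2 .
\end{equation}

\emph{Step 1: a variational bound.} Let $V$ have entries $V(x\pm1,x)=v^\pm(x,u)$. Then $\sM_u^*\sM_u=H_0+W+W'$, where $W=\sM^*V+V^*\sM$ and $W'$ has trace norm at most $C\|\psi\|^2$. Let $H=\max(H_0,1)$, which agrees with $H_0$ on the range of $P_0$, and let $J=H^{-1/2}(W+W')H^{-1/2}$. Then
\[
\sM_u^*\sM_u\le H^{1/2}(1+J)H^{1/2}\le H^{1/2}e^JH^{1/2}.
\]
The eigenvalues of the last matrix are the generalized eigenvalues of the pair $(H,e^{-J})$. Hence the product of the $n$ largest equals $\det(H|_E)/\det(e^{-J}|_E)$ for some $n$-dimensional subspace $E$, where $|_E$ denotes compression. Let $P$ be the orthogonal projection on $E$, and put $Q=P-P_0$ and $\cK=-\tr(QH)$.

Jensen's inequality gives $\log\det(e^{-J}|_E)\ge-\tr(PJ)$. Interlacing of eigenvalues and $H\le4$ give $\log\det(H|_E)\le2\log\lambda-\cK/4$. The entries of $P_0H^{-1}\sM^*$ between the sites $x$ and $x\pm1$ are
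\[
\frac1N\sum_{|\kappa|<\pi\rho}\frac{e^{\mp i\kappa/2}}{2\cos(\kappa/2)}=\frac\rho2 ,
\]
so $\tr(P_0H^{-1}W)=\rho\sum_x(v^++v^-)$. Therefore \eqref{eq:column} follows once we show
\begin{equation}\label{eq:LT}
|\tr(H^{-1/2}QH^{-1/2}W)|\le C\sqrt{\cK}\,\|\psi\| .
\end{equation}

Put $\mathsf e=|H-2-2\cos(\pi\rho)|$, so that $\mathsf e(\kappa)\ge c\,\big||\kappa|-\pi\rho\big|\ge c\pi/N$. In the Fourier basis $|Q(\kappa,\kappa)|=Q^2(\kappa,\kappa)$, because $P$ and $P_0$ are projections. Since $\tr Q=0$, it follows that
\[
\cK=\sum_\kappa\mathsf e(\kappa)|Q(\kappa,\kappa)|=\tr(\mathsf eQ^2).
\]
We split $Q$ into four blocks according to $P_0$ and $P_0^\perp=1-P_0$.

\emph{Step 2: the diagonal blocks.} Here we use Rumin's argument \cite{Rum}, as in \cite{FLLS}. Let $\gamma$ be $P_0^\perp PP_0^\perp$ or $P_0(1-P)P_0$, multiplied on both sides by $H^{-1/2}$. Then $0\le\gamma\le1$ and $\tr(\mathsf e\gamma)\le\cK$. The spectral projection $\Pi_r$ on $\{\mathsf e\le r\}$ satisfies $\Pi_r(x,x)\le Cr$. Hence
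\[
\tr(\mathsf e\gamma)=\sum_x\int_0^\infty\|\gamma^{1/2}(1-\Pi_r)\delta_x\|^2dr\ge\sum_x\int_0^\infty\big(\sqrt{\gamma(x,x)}-\sqrt{Cr}\big)_+^2dr\ge c\sum_x\gamma(x,x)^2 .
\]
The matrix $W$ is cyclic tridiagonal with Hilbert--Schmidt norm at most $C\|\psi\|$, and $2|\gamma(x,x')|\le\gamma(x,x)+\gamma(x',x')$. Thus $|\tr(\gamma W)|\le C\sqrt\cK\|\psi\|$.

\emph{Step 3: the off-diagonal blocks.} By Cauchy--Schwarz, their contribution to \eqref{eq:LT} is at most
\begin{equation}\label{eq:off}
2\sqrt\cK\Big(\sum_{|\kappa'|<\pi\rho<|\kappa|}\frac{|W(\kappa,\kappa')|^2}{\mathsf e(\kappa)+\mathsf e(\kappa')}\Big)^{1/2}.
\end{equation}
Fix $q\in(-\pi,\pi]$. At most $N|q|/2\pi$ terms have $\kappa-\kappa'=q$ modulo $2\pi$. For these terms, with $\hat\psi$ the unitary Fourier transform,
\[
|W(\kappa,\kappa')|^2\le\frac CN(\cos q-\cos2\pi\rho)^2\sum_\pm|\hat\psi^\pm(q)|^2,\qquad
\mathsf e(\kappa)+\mathsf e(\kappa')\ge c\dist(q,\{0,\pm2\pi\rho\}).
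\]
Since $|q|(\cos q-\cos2\pi\rho)^2\le C\dist(q,\{0,\pm2\pi\rho\})$, the sum in \eqref{eq:off} is at most $C\|\psi\|^2$. This proves \eqref{eq:LT}.
\end{proof}

\subsection{Heights and block sizes}
From here to the end of Section \ref{sec:drive}, $M\ge1$ and $\Gamma\ge1$ are parameters and $\ell$ is large in terms of both. The constants $c,C$ depend on none of them. With $D=\Gamma\log\ell$, set
\[
w=M\ell,\quad T=w^2,\quad s=2\lfloor w/D\rfloor,\quad m=\lceil200T/s\rceil,\quad S=ms,\quad N=\ell^3,\quad G=\lceil\ell^{3/5}\rceil.
\]
Note that $S\asymp w^2$ and $m\asymp DS/w$. Consider the subsets of $\TT$
\[
R=\{|x|\le w,\ 0\le u<S\},\qquad R_0=\{|x|\le\ell,\ -S\le u\le2S\},\qquad \cQ=\{|x|,|u|\le3S\},
\]
and the averages
\[
\Psi=\frac1{|R|}\sum_{p\in R}\bar h(p),\qquad Y=\frac1m\sum_{i=0}^{m-1}\bar h(0,is).
\]
Let $\cG$ be the event that all blocks meeting $R\cup R_0$ have size less than $G$ and that
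\[
\sum_{B\cap R\ne\emptyset}g_B^4\le C_0wS,\qquad\sum_{B\cap R_0\ne\emptyset}g_B^4\le C_0\ell S,\qquad\sum_{B\subset R}g_B\ge wS/C_0 .
\]

\begin{lemma}\label{lem:static}
For a suitable absolute constant $C_0$:
\begin{enumerate}[(a)]
\item $\nu(|\bar h(p)-\Psi|\ge y)\le\ell^Ce^{-y}$ for all $p\in\cQ$ and $y\ge0$;
\item $\nu(Y-\Psi\ge\delta D)\le e^{-c\delta^2D^2S/w}$, if $\delta\in(0,1)$ is fixed and $\Gamma$ is large in terms of $\delta$;
\item $\nu(\cG^{\tt c})\le\exp(-\ell^{11/10})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The edges $(\pm1,\pm1)$ make $\TT$ a square lattice. Any two points $p,p'$ are joined by a unit flow bounded by $1$, supported within distance $C|p-p'|$ of $p$, with sum of squares at most $C\log(2+|p-p'|)$. For instance, average the lattice approximations of broken lines from $p$ to $p'$ through a point of their bisector. Summing the increments of $F\bar h$ against this flow, Proposition \ref{prop:gauss} gives $\nu(e^{|\bar h(p)-\bar h(p')|})\le\ell^C$ for $p,p'\in\cQ$. Now average over $p'\in R$ and use Jensen's inequality.

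(b) Let $\Psi^\circ$ be the average of $\bar h(0,u)$ over even $u\in[0,S)$. Then $m(Y-\Psi^\circ)$ is a sum of $m$ terms. The $i$-th term is the difference between $\bar h(0,is)$ and the average of $\bar h(0,u)$ over $is\le u<(i+1)s$. Represent it by an average of the above flows, supported within distance $Cs$ of $(0,is)$. Each edge is used by at most $C$ indices $i$, so $\nu(e^{cm(Y-\Psi^\circ)})\le\ell^{Cm}$. For $\Gamma$ large this gives
\[
\nu(Y-\Psi^\circ\ge\delta D/2)\le e^{-c\delta Dm}.
\]
Next, summing increments within each column,
\[
\alpha(\Psi^\circ-\Psi)=\sum\psi\,F(\eta-\rho)+O(1),
\]
where $|\psi|\le C/S$ and $\psi$ is supported on $CwS$ sites. Hence $\nu(e^{b(\Psi^\circ-\Psi)})\le2e^{Cb+Cb^2w/S}$ for $0\le b\le cS$. Taking $b=c\delta DS/w$ completes the proof of (b).

(c) We use the following consequence of Proposition \ref{prop:gauss}, obtained by taking $\psi^+=\psi^-$ equal to a small multiple of $\varsigma$. If $X$ is a set of sites and $\varsigma:X\to\{-1,1\}$, then
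\begin{equation}\label{eq:set}
\nu\Big(\sum_X\varsigma\,F(\eta-\rho)\ge|X|/4\Big)\le2e^{-c|X|}.
\end{equation}

A block of size $g$ in column $u$ forces $g$ consecutive occupied sites in column $u+1$, and distinct blocks force disjoint sets of sites. Suppose $G$ consecutive sites of a column are occupied. Paths move by one unit per step, so in each of the next $\lfloor G/4\rfloor$ columns the same range of $x$ contains at least $3G/4-2$ paths. By \eqref{eq:set} and a union bound, the probability that some block of size at least $G$ meets $R\cup R_0$ is at most $\ell^Ce^{-cG^2}$.

At an interior site of an occupied interval, $F(\eta-\rho)=\alpha(1-\rho)\ge1$. By \eqref{eq:set}, given disjoint intervals of sizes $g_1,g_2,\ldots\ge3$ are all blocks with probability at most $2e^{-c'\sum g_j}$. Let $R'$ be $R$ or $R_0$, and let $b=c'/(2G^3)$. For $g\le G$ we have $e^{bg^4}-1\le bg^4e^{c'g/2}$, and at most $g|R'|$ intervals of size $g$ meet $R'$. Expanding the product over blocks,
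\[
\nu\Big[\prod_{B\cap R'\ne\emptyset,\ 3\le g_B\le G}e^{bg_B^4}\Big]\le2\exp\Big(\sum_{g\ge3}g|R'|\,bg^4e^{-c'g/2}\Big)\le2e^{Cb|R'|}.
\]
Blocks of size at most $2$ contribute at most $16|R'|$ to $\sum g_B^4$. Since $b|R'|\ge c\ell^{6/5}$, the two upper bounds in $\cG$ fail with probability at most $e^{-c\ell^{6/5}}$.

For the lower bound, consider the rectangle $\{|x|\le w/2,\ 0\le u<S\}$. In the absence of long blocks, $\sum_{B\subset R}g_B$ is at least the number of turns of the paths in this rectangle. The restriction of $\eta$ to the rectangle is determined by the entering steps and the positions of the turns. So there are at most $e^{c''wS}$ restrictions with fewer than $wS/C_0$ turns, where $c''$ is as small as we wish if $C_0$ is large. On the other hand, $F\eta$ is always within $0.13$ of an integer, while $\alpha\rho\in[0.44,0.56]$. Hence $|F(\eta-\rho)|\ge1/4$ everywhere, and by \eqref{eq:set} each restriction has probability at most $2e^{-cwS}$. A union bound concludes the proof.
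\end{proof}

\section{On a driven dynamics of monotone surfaces}\label{sec:drive}

\subsection{Two stationary processes}
Fix $0\le\eps\le1/\ell$. On the torus, we add to the surface dynamics extra downward jumps within blocks. In a block of size $g$ with $k$ peaks:
\begin{itemize}
\item the \emph{long drive} changes $k$ to each $j\in\{0,\dots,k-1\}$ at rate $\eps$;
\item the \emph{short drive} changes $k$ to $k-1$ at rate $\eps k(g-k+1)$.
\end{itemize}
The long drive is the process of \cite{BF,Ton}. The short drive is obtained by decomposing its jumps into single flips. We use three processes, all started from $\nu$:
\begin{itemize}
\item $h^{\rm I}$ has the long drive in all blocks;
\item $h^{\rm II}$ has the short drive in the blocks meeting $R_0$, and the long drive in the others;
\item $\hat h$ has no drive in the blocks meeting $R_0$, and the long drive in the others.
\end{itemize}
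For either drive, the rate out of a configuration minus the rate into it is $\eps(2k-g)$ per block. Indeed,
\[
k-(g-k)=k(g-k+1)-(k+1)(g-k)=2k-g .
\]
Summing over blocks gives $\eps$ times the number of peaks minus the number of valleys. This vanishes, since the paths are closed loops. So $\nu$ is stationary for $h^{\rm I}$ and $h^{\rm II}$.

To realize the long drive, give each point $p$ a third clock, of rate $\eps$. When it rings and $p$ carries a peak, replace $h$ by the largest height function below $h$ whose value at $p$ is at most $h(p)-1$. This turns into valleys the peak at $p$ and all peaks of its block with smaller $x$. The map preserves order: if $h\le h'$, $h(p)=h'(p)$ and $p$ carries a peak of $h'$, then it also carries a peak of $h$. Hence $h^{\rm I}$ is increasing in the up clocks and decreasing in the other two families. Moreover, $\hat h$ is obtained by ignoring some rings of the third family, so $\hat h_t\ge h_t^{\rm I}$ when they have the same initial condition.

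Given a number $a$, we choose the initial lift so that $\Psi(0)\in[a,a+1)$. Let $\sigma$ be the first time at which the configuration is not in $\cG$.

\begin{lemma}\label{lem:dyn}
There are absolute constants $0<c_1<C_1$ such that, for $h^{\rm I}$ and $h^{\rm II}$ and all $y\ge0$:
\begin{enumerate}[(a)]
\item $\bP(\sigma\le T+1)\le\ell^C\exp(-\ell^{11/10})$;
\item $\bP(\Psi(T)-\Psi(0)\ge-c_1\eps T,\ \sigma>T)\le e^{-c\eps^2wST}$;
\item $\bP(\exists t\le T,\,p\in\cQ:\ \bar h_t(p)\le a-C_1\eps T-y)\le\ell^C\big(e^{-y/2}+\exp(-\ell^{11/10})\big)$;
\item if $\eps=0$, then $\bP(\exists t\le T,\,p\in\cQ:\ |\bar h_t(p)-a|\ge y)\le\ell^Ce^{-y/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The total rate of jumps in the columns $|u|\le3S+1$ is at most $\ell^C$. So an event about the heights in $\cQ$, or the blocks meeting $\cQ$, persists for a time $\ell^{-C}$ with probability at least $1/e$ once it occurs. Its probability of occurring before a time $t\le T+1$ is therefore at most $\ell^C$ times the supremum of its probabilities at fixed times up to $t+1$. With stationarity and Lemma \ref{lem:static}(c), this proves (a).

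For a jump $\omega\to\omega'$, let $r(\omega,\omega')$ be its rate and $\Delta$ the change in $|R|\Psi$. For $b\in\RR$ put
\[
U_b(\zeta)=\frac12\sum_{\omega\to\omega':\ \zeta\in\{\omega,\omega'\}}r(\omega,\omega')(e^{b\Delta}-1).
\]
As the uniform measure is stationary, $\sum r\,\phi(\omega)^2=\sum r\,\phi(\omega')^2$ for every function $\phi$, the sums being over all jumps. Consequently
\[
\sum_{\omega\to\omega'}r(\omega,\omega')\big(e^{b\Delta}\phi(\omega)\phi(\omega')-\phi(\omega)^2\big)\le\sum_\zeta U_b(\zeta)\phi(\zeta)^2 .
\]
The corresponding Feynman--Kac semigroup is thus a contraction of $L^2(\nu)$, which gives
\begin{equation}\label{eq:FK}
\bE\exp\Big(b|R|(\Psi(t)-\Psi(0))-\int_0^tU_b\,dt'\Big)\le1 .
\end{equation}

Let $|b|\le1/\ell$. The symmetric flips contribute at most $Cb^2wS$ to $U_b$. For the drive in a block $B$, the sum of $r|\Delta|$ over incoming and outgoing jumps is at most $\eps g_B^2$, and it is at least $\eps g_B$ if $B\subset R$. Indeed, for $B\subset R$ it equals
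\[
\eps\,\frac{k(k+1)+(g-k)(g-k+1)}2\qquad\text{or}\qquad\eps\,\big(2k(g-k)+g\big),
\]
for the long and the short drive respectively. On $\cG$ we also have $|b\Delta|\le1$. Therefore, on $\cG$,
\[
U_b\le(Cb^2-c\eps b)wS\quad\text{if }b\ge0,\qquad U_b\le(Cb^2+C\eps|b|)wS\quad\text{if }b\le0 .
\]
Taking $b$ to be a small multiple of $\eps$ in \eqref{eq:FK} gives (b). Taking $b=-1/|R|$ gives, for $t\le T+1$,
\[
\bP\big(\Psi(t)-\Psi(0)\le-C_1\eps T-y,\ \sigma>t\big)\le2e^{-y}.
\]
If $\eps=0$, then $U_b\le Cb^2wS$ everywhere, and $b=\pm1/|R|$ gives $\bP(|\Psi(t)-\Psi(0)|\ge y)\le4e^{-y}$. Combining these two bounds with Lemma \ref{lem:static}(a) and the first paragraph yields (c) and (d).
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
By translation we may take $p=(0,0)$. Choose $n$ odd with $|\rho+2\Phi'(0)|\le1/N$, and put $\Pi(x)=\Phi(0)-\rho x/2$. By concavity, and since $S\ll N$, we have $\Phi\le\Pi+1$ on $\cQ$. All processes below use the same up and down clocks in $\cQ$.

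\begin{proof}[Proof of (i)]
We may assume $y\ge4$. If $y\ge8T$, the event requires $y$ rings of the up clock at $p$, which has probability at most $e^{-y}$. Otherwise, consider the torus process with $\eps=0$ and $a=\Phi(0)+y/2$. By Lemma \ref{lem:dyn}(d), except with probability $\ell^Ce^{-y/8}$, it stays strictly between $\Pi+y/4$ and $\Pi+3y/4$ on $\cQ$ until time $T$. In particular it stays above $h_0$ and $f$ there. It then dominates $h_t$ at $p$, unless a chain of length $45T$ ends at $p$. The latter has probability at most $e^{-T}\le e^{-y/8}$.
\end{proof}

\begin{proof}[Proof of (ii)]
Choose
\[
\eps=\frac D{4C_1T},\qquad\delta=\frac{c_1}{16C_1},\qquad a=\Phi(0)+\delta D,
\]
so that $C_1\eps T=D/4$ and $c_1\eps T=4\delta D$.

\emph{Step 1: restriction to a rectangle.} Let $f'=\lfloor\Pi-D/2\rfloor$, so that $f\le f'$ on $\cQ$. Let $h^{(0)}$ be the surface dynamics with floor $f'$ which evolves only in $\{|x|\le\ell-2,\ |u|<S\}$. It is frozen to $f'$ outside this rectangle, and inside it starts from
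\[
\max\Big(f',\ \big\lfloor\Phi(x)-\tfrac1{100}(|u|-S/2)_+\big\rfloor\Big).
\]
This formula defines a height function. By the assumption on $\Phi$, it equals $f'$ at the points adjacent to the rectangle. Put
\[
q=\bP\big(h^{(0)}_T(p)\ge\Phi(0)-\delta D\big).
\]
Consider the points with $|x|\in\{\ell-1,\ell\}$ and $|u|\le S/2$. By (i), except with probability $\ell^Ce^{-D/32}$, we have $h_t\le\Phi+D/4\le f'$ at all these points until time $T$. Also $h_0\le h_0^{(0)}$ in the part of the rectangle with $|u|\le S/2$, and $S/2\ge100T$. By monotonicity and \eqref{eq:chain}, the probability in (ii) is at most $q+\ell^Ce^{-D/32}+e^{-T}$. It remains to prove $q\le2e^{-cD}$.

\emph{Step 2: many points at once.} For $0\le i<m$, let $h^{(i)}$ be the analogue of $h^{(0)}$ in the rectangle translated by $(0,is)$. This rectangle and the points adjacent to it lie in $R_0$. The event $E_i=\{h_T^{(i)}(0,is)\ge\Phi(0)-\delta D\}$ has probability $q$. Let
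\[
E=\{h_0^{\rm I}\ge\Pi+1\text{ on }R_0\}\cap\{h_t^{\rm I}\ge f'\text{ on }R_0\text{ for all }t\le T\}.
\]
By Lemmas \ref{lem:static}(a) and \ref{lem:dyn}(c), $\bP(E)\ge1/2$ if $\Gamma$ is large. Given $h_0^{\rm I}$, all these events are increasing in the up clocks and decreasing in the other clocks, and the $E_i$ do not depend on $h_0^{\rm I}$. Harris' inequality for Poisson processes \cite[Theorem 20.4]{LP} gives
\[
\bP\Big(E\cap\bigcap_iE_i\Big)\ge q^m/2 .
\]

On $E$ we have $\hat h_t\ge h^{\rm I}_t\ge f'$ in $R_0$. In $R_0$ the process $\hat h$ moves only by the flips of the surface dynamics, so it dominates every $h^{(i)}$ there. On $E\cap\bigcap_iE_i$ it therefore realizes the event
\[
\mathcal E=\{Y(T)-\Psi(0)\ge-3\delta D\}.
\]
Writing $\hat\bP$ and $\bP^{\rm II}$ for the laws of $\hat h$ and $h^{\rm II}$, we have shown
\begin{equation}\label{eq:harris}
q^m\le2\hat\bP(\mathcal E).
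\end{equation}

\emph{Step 3: change of measure.} On $\mathcal E$, either $\Psi(T)-\Psi(0)\ge-4\delta D$ or $Y(T)-\Psi(T)\ge\delta D$. We have $\eps^2wST\asymp D^2S/w\ll\ell^{11/10}$. So Lemma \ref{lem:dyn}(a),(b), stationarity and Lemma \ref{lem:static}(b) give
\[
\bP^{\rm II}(\mathcal E\cup\{\sigma\le T\})\le e^{-c_2D^2S/w},
\]
where $c_2>0$ does not depend on $M$.

The jump rates $\hat r$ and $r$ of the two processes differ only for downward flips in blocks meeting $R_0$. There $\hat r=1/2$ and $r=1/2+\eps k(g-k+1)$. On $\cG$, therefore,
\[
\sum\frac{(\hat r-r)^2}{r}\le2\eps^2\sum_{B\cap R_0\ne\emptyset}g_B^4\le2C_0\eps^2\ell S .
\]
Let $\mathcal L_t$ be the density of $\hat\bP$ with respect to $\bP^{\rm II}$ up to time $t$. Then $\mathcal L_t^2\exp(-\int_0^t\sum(\hat r-r)^2/r)$ is the density of the process with rates $\hat r^2/r$, hence a martingale of mean one. Stop at $\sigma\wedge T$, at which time the event $\mathcal E\cup\{\sigma\le T\}$ is determined. Cauchy--Schwarz gives
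\[
\hat\bP(\mathcal E)\le e^{C_0\eps^2\ell ST}\,\bP^{\rm II}(\mathcal E\cup\{\sigma\le T\})^{1/2}\le\exp\Big[\Big(\frac CM-\frac{c_2}2\Big)\frac{D^2S}{w}\Big].
\]
Now fix $M\ge4C/c_2$. Since $m\asymp DS/w$, \eqref{eq:harris} yields $q\le2e^{-cD}$.
\end{proof}

\section{The lifetime of a box (lower bound)}\label{sec:LB}

The notation of this section is independent of that of Sections \ref{sec:UB}--\ref{sec:drive}.

\begin{prop}\label{prop:bar}
For $1\le L\le L'$, the box $\Lambda'$ with sides $2L,\dots,2L,2L'$ satisfies
\[
\bP(\tau_+\le cLL')\le\exp(-cL^{d-2}L').
\]
\end{prop}

\begin{proof}[Proof of \eqref{eq:lower} (assuming Proposition \ref{prop:bar})]
Take $L=\lfloor L_1/2\rfloor$ and $L'=\lfloor L_d/2\rfloor$. Then $\Lambda$ contains at least $c|\Lambda|/(L^{d-1}L')$ disjoint translates of $\Lambda'$. Their dynamics with ``$+$'' boundary conditions are independent, and each is contained in $A_t$.
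\end{proof}

A site of $\Lambda'$ which is not on one of the two end faces can flip only after one of its neighbors has flipped. So $\tau_+\le T$ requires a chain of length $L'$ ending at a central site. By \eqref{eq:chain}, Proposition \ref{prop:bar} holds for bounded $L$. From now on $L$ is large.

\subsection{Centered sets}
Put $\ell_1=\dots=\ell_{d-1}=L$ and $\ell_d=L'$. Label the sites of $\Lambda'$ by $z_i\in\{\pm1,\dots,\pm\ell_i\}$, the values $-1$ and $1$ being adjacent. In each direction $i$, a site has an \emph{outward} neighbor, with larger $|z_i|$, and an \emph{inward} neighbor.

For $k\in\mathbb N^d$, let $\langle z\rangle_k$ be the smallest box containing $z$ and $\prod_i[-k_i,k_i]$, and put
\[
O_kA=\{z:\langle z\rangle_k\subset A\}.
\]
This is the union of the boxes in $A$ which contain $\prod_i[-k_i,k_i]$. Hence $O_kO_{k'}=O_{k'}O_k=O_k$ if $k'\le k$ coordinatewise. Call $A\subset\Lambda'$ \emph{centered} if $O_{\bf1}A=A$, where ${\bf1}=(1,\dots,1)$. A line parallel to an axis either misses a centered set or meets it in an interval containing the coordinates $\pm1$. We call such an interval a \emph{row}. Define
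\[
\cP(A)=\sum_{i=1}^d\frac{\ell_i}L\,\#\{\text{rows of $A$ in direction $i$}\},\qquad\text{so that}\quad\cP(\Lambda')\asymp L^{d-2}L'.
\]

We use three kinds of moves between centered sets.
\begin{itemize}
\item A \emph{flip} adds or removes a site $z$ with $\min_i|z_i|\ge2$, provided the result is centered. Each flip has rate $1/2$. Flips are reversible and preserve $\cP$.
\item A \emph{collapse} replaces $A$ by $O_{\bf1}(A\setminus\{z\})$, where $z\in A$ has $\min_i|z_i|=1$ and no outward neighbor in $A$. It has rate $1/2$ for each such $z$.
\item A \emph{cut} replaces $A$ by some $O_kA$, at a deterministic time specified below.
\end{itemize}
Each line in direction $d$ offers at most four flips or collapses, so at most $CL^{d-1}$ are available in total.

Let $\tilde A_t$ be the resulting process started from $\Lambda'$, with removals driven by the $+$ clocks and additions by the $-$ clocks. Then $\tilde A_t\subset A_t$ at all times. Indeed, a site of $\tilde A_t$ has its $d$ inward neighbors in $\tilde A_t$. So it can leave $A_t$ only at a $+$ ring and only if all its outward neighbors are ``$+$'', in which case it also leaves $\tilde A_t$. A site added to $\tilde A_t$ has $d$ ``$-$'' neighbors, so it belongs to $A_t$ after the ring.

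Say that a centered set $A'\subset A$ is a \emph{trim} of $A$ if every point of $A\setminus A'$ lies on a row of $A$ disjoint from $A'$.

\begin{lemma}\label{lem:count}
Collapses and cuts produce trims. For every centered $A'$ and every $b\ge2$,
\[
\sum_{A:\ A'\text{ is a trim of }A}e^{-b(\cP(A)-\cP(A'))}\le\exp(Ce^{-b/2}L^{d-1}).
\]
\end{lemma}

\begin{proof}
In a collapse at $z$ with $|z_i|=1$, the condition $z\in\langle z'\rangle_{\bf1}$ does not depend on $z'_i$. So entire rows in direction $i$ are removed.

For a cut, suppose that all $d$ rows through $z\in A$ meet $O_kA$. Then $A$ contains every point of $\langle z\rangle_k$ having some coordinate in $[-k_i,k_i]$. The remaining points of $\langle z\rangle_k$ lie in $\langle z\rangle_{\bf1}\subset A$. Hence $z\in O_kA$.

The set $A$ is determined by $A'$ and the lost rows. For each direction $i$, put $i'=d$ if $i<d$, and $i'=1$ if $i=d$. Consider a plane spanned by the directions $i$ and $i'$. In its half $\{z_{i'}>0\}$, the lost rows in direction $i$ are the first $n$ after those meeting $A'$, for some $n\ge0$. Their left and right ends form two monotone sequences, each with at most $\ell_i$ possible values. With $x=e^{-b\ell_i/2L}$, this half-plane contributes at most the factor
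\[
\sum_{n\ge0}x^{2n}\binom{\ell_i+n-1}{n}^2\le(1-x)^{-2\ell_i}\le e^{C\ell_ix}\le\exp(CLe^{-b/2}).
\]
The same holds for $\{z_{i'}<0\}$, and there are $CL^{d-2}$ half-planes in total.
\end{proof}

Let $J$ be the largest integer with $4^{dJ}\le\sqrt L$. For $0\le j\le J$ let
\[
I_j=\{k\in\mathbb N^d:\ 4^{-j-1}\ell_i<k_i\le2\cdot4^{-j-1}\ell_i\text{ for all }i\},
\]
and let $k^j$ be the largest element of $I_j$. Define
\[
\cP_j(A)=\frac1{|I_j|}\sum_{k\in I_j}\cP(O_kA),\qquad N_j(A)=\cP(A)-\cP_j(A)\ge0 .
\]
Thus $N_j$ is a smoothed count of the rows which are short on scale $j$.

\begin{lemma}\label{lem:flip}
A flip changes $N_j$ by at most $C4^{dj}/L$. For $j\ge1$, at most $4N_{j-1}(A)$ of the flips available at $A$ change $N_j$.
\end{lemma}

\begin{proof}
Consider the removal of $z$ from $A$, so that $z$ has no outward neighbor in $A$. Fix $k\in I_j$ and put $\mathcal I=\{i:|z_i|=k_i\}$. If $z'$ is lost from $O_kA$, then $z$ belongs to the box $\langle z'\rangle_k\subset A$, and must be one of its vertices. Hence $z'_i=z_i$ for all $i\notin\mathcal I$.

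It follows that only rows with directions in $\mathcal I$ can be lost. So $\cP(O_kA)$ is unchanged if $\mathcal I=\emptyset$, and otherwise decreases by at most $CL^{-1}\prod_{i\in\mathcal I}\ell_i$. For uniform $k\in I_j$, a given value of $\mathcal I$ has probability at most $\prod_{i\in\mathcal I}(C4^j/\ell_i)$. This gives the first claim.

If a flip at $z$ changes $N_j$, then $|z_i|\le k^j_i$ for some $i$. The row of $A$ on the line through $z$ in direction $i$ ends at $z$ or next to it. It is therefore absent from $O_kA$ for every $k\in I_{j-1}$, and contributes at least $1$ to $N_{j-1}(A)$. Each row accounts for at most four flips.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bar}}
Let $\beta$ and $B$ be large constants, chosen below in terms of $d$. For $1\le j\le J-1$, apply the cut $O_{k^j}$ at every positive multiple of $L^2B^{-j}$. Simultaneous cuts are performed one after the other. Let $\theta_j(t)$ decrease linearly from $2\beta(j+1)$ to $\beta(j+1)$ between consecutive cuts of level $j$, and be reset at each of them. For $j\in\{0,J\}$ let $\theta_j\equiv\beta(j+1)$. Define
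\[
\phi_t(A)=\sum_{j=0}^J\theta_j(t)N_j(A)-\cP_0(A),\qquad g_t(A)=e^{\phi_t(A)}\,\bP(\tilde A_t=A).
\]
Since $N_j(\Lambda')=0$ and $\phi_t(\emptyset)=0$, the $\ell^2$ norms over centered sets satisfy
\begin{equation}\label{eq:ends}
\|g_0\|=e^{-\cP(\Lambda')},\qquad\bP(\tau_+\le T)\le\bP(\tilde A_T=\emptyset)\le\|g_T\| .
\end{equation}
We bound the growth of $\|g_t\|^2$ caused by each kind of move. Below, $\Delta=\phi(A')-\phi(A)$ for a move $A\to A'$.

\emph{Flips.} By Lemma \ref{lem:flip} and the choice of $J$, we have $|\Delta|\le1$ for $L$ large. A pair $A,A'$ related by a flip contributes to $\frac d{dt}\|g_t\|^2$ the amount
\[
2\cosh(\Delta)\,g(A)g(A')-g(A)^2-g(A')^2\le\Delta^2\big(g(A)^2+g(A')^2\big).
\]
Apply Cauchy--Schwarz over $j$ with weights $2^{-j}$, and use Lemma \ref{lem:flip}. For the levels $j=0,1$ we only use that there are at most $CL^{d-1}$ flips. This gives
\[
\sum_{\text{flips at }A}\Delta^2\le C\beta^2L^{d-3}+\frac{C\beta^2}{L^2}\sum_{j=2}^J2^j(j+1)^24^{2dj}N_{j-1}(A).
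\]
The time dependence of the weights contributes $2\sum_A\dot\phi_t(A)g(A)^2$, where
\[
\dot\phi_t(A)=-\frac\beta{L^2}\sum_{j=1}^{J-1}(j+1)B^jN_j(A).
\]
Choose $B=C'\beta$, with $C'$ large in terms of $d$ only. Then this negative term absorbs the sum over $j\ge2$. The two effects together contribute at most $C\beta^2L^{d-3}\|g_t\|^2$.

\emph{Collapses.} Consider a collapse $A\to A'$ at $z$, with $|z_i|=1$, and put $n=\cP(A)-\cP(A')\ge1$. If $k_i\ge2$, no box $\langle z'\rangle_k\subset A$ contains $z$, since it would also contain an outward neighbor of $z$. So all the $\cP_j$ are unchanged, and $\Delta\le-\beta(J+1)n$. If $r\le CL^{d-1}$ is the total rate of the transition $A\to A'$, it contributes
\[
2r\big(e^{\Delta}g(A)g(A')-g(A)^2\big)\le\tfrac r2\,e^{2\Delta}g(A')^2 .
\]
By Lemma \ref{lem:count}, for each $A'$,
\[
\sum_Ar\,e^{2\Delta}\le CL^{d-1}e^{-\beta(J+1)}\exp\big(Ce^{-\beta(J+1)/2}L^{d-1}\big).
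\]
As $J+1\ge(\log L)/(3d)$, this is at most $1$ if $\beta\ge6d^2$ and $L$ is large. So collapses contribute at most $\|g_t\|^2$.

\emph{Cuts.} At a cut $A\to A'$ of level $j$, put again $n=\cP(A)-\cP(A')$. For $j'\ge j$ we have $N_{j'}(A')=0$; in particular, resetting $\theta_j$ costs nothing. For $j'<j$, $\cP_{j'}$ is unchanged and $N_{j'}$ decreases by $n$. Hence $\Delta\le-\beta jn$. By Cauchy--Schwarz and Lemma \ref{lem:count}, the cut multiplies $\|g\|^2$ by at most $\exp(Ce^{-\beta j}L^{d-1})$. There are at most $TB^j/L^2$ cuts of level $j$ up to time $T$. Fix $\beta\ge6d^2$ so large that $Be^{-\beta}\le1/2$. Then all cuts together contribute a factor at most $\exp(CL^{d-3}T)$.

Since $d\ge3$, the three estimates give $\|g_T\|\le e^{CL^{d-3}T}\|g_0\|$. By \eqref{eq:ends},
\[
\bP(\tau_+\le T)\le\exp\big(CL^{d-3}T-cL^{d-2}L'\big).
\]
Taking $T$ to be a small multiple of $LL'$ proves Proposition \ref{prop:bar}, and with it Theorem \ref{th:main}.\qed

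\begin{thebibliography}{99}

\bibitem{AT} A. Aggarwal, F. Toninelli, \emph{Mixing times for Glauber dynamics of lozenge tilings of the hexagon}, arXiv:2605.26664.

\bibitem{BF} A. Borodin, P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. 325 (2014).

\bibitem{CMST} P. Caputo, F. Martinelli, F. Simenhaus, F. L. Toninelli, \emph{``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion}, Comm. Pure Appl. Math. 64 (2011); arXiv:1007.3599.

\bibitem{CMT} P. Caputo, F. Martinelli, F. L. Toninelli, \emph{Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach}, Comm. Math. Phys. 311 (2012).

\bibitem{CSS} L. Chayes, R. H. Schonmann, G. Swindle, \emph{Lifshitz' law for the volume of a two-dimensional droplet at zero temperature}, J. Stat. Phys. 79 (1995).

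\bibitem{Dav} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).

\bibitem{FSS} L. R. Fontes, R. H. Schonmann, V. Sidoravicius, \emph{Stretched exponential fixation in stochastic Ising models at zero temperature}, Comm. Math. Phys. 228 (2002).

\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, \emph{A positive density analogue of the Lieb--Thirring inequality}, Duke Math. J. 162 (2013).

\bibitem{GG} S. Ganguly, R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.

\bibitem{Lac} H. Lacoin, \emph{Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension}, Comm. Math. Phys. 318 (2013).

\bibitem{LST} H. Lacoin, F. Simenhaus, F. L. Toninelli, \emph{Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow}, J. Eur. Math. Soc. 16 (2014).

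\bibitem{LT} B. Laslier, F. L. Toninelli, \emph{Lozenge tilings, Glauber dynamics and macroscopic shape}, Comm. Math. Phys. 338 (2015).

\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{Lif} I. M. Lifshitz, \emph{Kinetics of ordering during second-order phase transitions}, Soviet Phys. JETP 15 (1962).

\bibitem{LRS} M. Luby, D. Randall, A. Sinclair, \emph{Markov chain algorithms for planar lattice structures}, SIAM J. Comput. 31 (2001).

\bibitem{Rum} M. Rumin, \emph{Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J. 160 (2011).

\bibitem{Ton} F. L. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. 45 (2017).

\bibitem{Wil} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).

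\end{thebibliography}

\end{document}
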